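\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cZ}{\mathcal{Z}}
\title{Learning the Basis for Sparse Principal Components Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}\textbf{Extended Abstract}\end{center}
{\small
Sparse principal components analysis starts from an orthonormal basis in which the signals are known to be sparse. Johnstone and Lu took this basis as given and left its selection as an open problem. We ask how many noisy signals are needed to learn the basis when every orthonormal basis of $\R^p$ is a candidate. The same question governs whether sparsity can separate principal components when there are as many components as cases.

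The problem is a matrix factorization of extensive rank: both factors are unknown, and all dimensions grow in proportion. The rigorous theory of spiked models does not reach this regime. Statistical physics predicts two phases in it, separated by a discontinuous transition. In the first phase the coefficients might as well be Gaussian. In the second the individual factors become visible.

We prove this picture for orthonormal bases, for every bounded symmetric coefficient law with excess kurtosis $\kappa\ne0$, and for every fixed, sufficiently small fraction $s$ of signal variance. There is a sharp critical sample size
\[
 n^*=\big(\beta_c+O(s)\big)\,\frac{24\,p}{\kappa^2s^4},
\]
where $\beta_c$ is an explicit universal constant. Below $n^*$, the divergence of the data from white noise is $o(p^2)$, and every estimated basis misses almost all of the true vectors. At $n^*$, the correlation with the true basis jumps by an amount that does not depend on $s$. We also give a variational formula for the divergence at all sample sizes, with error $O(sp^2)$.

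As a consequence, in the multi-component model with proportionally many components, the spikes can lie far above the usual threshold for PCA while sparsity of the loadings remains of no use for prediction.
}

\section{Introduction}

Let $o_1,\dots,o_p$ be an orthonormal basis of $\R^p$, stored as the rows of a matrix $O$. We observe $n$ independent signals
\begin{equation}\label{eq:model}
 y_i=O^Tx_i,\qquad x_i=\sqrt s\,\theta_i+\sqrt{1-s}\,z_i,\qquad i=1,\dots,n.
\end{equation}
The coefficients $\theta_{i\nu}$ are independent copies of a variable $\theta$ with mean zero and variance one. The noise $z_i$ is $N_p(0,I)$, and $s$ is the fraction of the variance due to signal. In matrix form, $Y=XO$. A typical example has $\theta=\pm\epsilon^{-1/2}$ with probability $\epsilon/2$ each and $\theta=0$ otherwise, so that each signal uses a fraction $\epsilon$ of the basis.

Johnstone and Lu (2009) showed that a known sparse basis can make principal components consistently estimable when ordinary PCA is not. They named basis selection as a subject for further work. For structured libraries of bases there are fast selection methods (Coifman and Wickerhauser, 1992). In \eqref{eq:model} the library is the whole orthogonal group. The covariance of $y_i$ is the identity, so it gives no hint of $O$.

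The model has a second reading. Regard the rows of $Y$ as variables and its columns as cases. Then $Y$ follows Johnstone and Lu's multi-component model, with as many components as cases, sparse loadings $\sqrt s\,\theta_{i\nu}$ and orthonormal scores $O$. Finding $O$ is now the rotation problem of factor analysis (Rohe and Zeng, 2023).

Under the names of dictionary learning and independent component analysis, the problem has a large literature on algorithms and rates. See Spielman, Wang and Wright (2012), Zhai et al.\ (2020) and Auddy and Yuan (2025). The last of these shows that the statistical scale is $n\asymp p$. Exact results on this scale have been elusive. For a fixed number of components the limiting Bayes risk is known (Lelarge and Miolane, 2019), and this theory has been extended to slowly growing rank (Barbier, Ko and Rahman, 2024). At extensive rank, exact answers are known for rotationally invariant priors (Maillard et al., 2022; Troiani et al., 2022), which have no preferred basis.

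For sparse priors at extensive rank, a replica solution was proposed by Sakata and Kabashima (2013) and Kabashima et al.\ (2016). Maillard et al.\ (2022) argued that it is not exact. Semerjian (2024) argued that estimators of bounded polynomial degree gain nothing from the prior. The work closest to ours is that of Barbier, Camilli, Ko and Okajima (2025), on symmetric matrix factorization. From simulations and mean-field calculations they predicted a universal phase, in which the mutual information is that of a Gaussian prior, ending in a discontinuous transition. We know of no proof of such a phase diagram in any extensive-rank matrix factorization.

We prove it for model \eqref{eq:model} when $s$ is a small constant. There are two assertions.

(a) Up to a sharp critical sample size, proportional to $p$, sparsity is invisible at leading order and the basis cannot be estimated.

(b) At that sample size a positive fraction of the basis becomes estimable at once. The location of the jump is given by a one-dimensional variational problem.

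\section{The need for many signals: a sharp transition}

We assume throughout that $\theta$ is symmetric and bounded, with
\[
 E\theta^2=1,\qquad \kappa=E\theta^4-3\neq0.
\]
In the example above, $\kappa=\epsilon^{-1}-3$. The basis $O$ is drawn from Haar measure on the orthogonal group. The law of $\theta$ and the number $s$ stay fixed as $p\to\infty$. Sample size is measured by
\[
 \beta=\frac{n\delta}{p},\qquad \delta=\frac{\kappa^2s^4}{24},
\]
so that bounded $\beta$ means $n=O(p)$.

If $\theta$ were Gaussian, $Y$ would be white noise. Let $P_Y$ be the law of $Y$ and $\gamma$ the standard Gaussian law, and put
\[
 F_p(\beta)=p^{-2}\,\KL(P_Y\,\|\,\gamma).
\]
By the chain rule, $p^2F_p$ is the total log loss saved by the best sequential predictor of $y_1,\dots,y_n$, compared with ignoring sparsity. It also determines the mutual information, since $I(O;Y)=\KL(P_X\|\gamma)-p^2F_p$.

The basis is identifiable only up to order and signs. We therefore score an orthogonal estimate $\tilde O$ by
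\[
 \|\tilde OO^T\|_4^4=\sum_{\mu,\nu}\ip{\tilde o_\mu}{o_\nu}^4 .
\]
The score lies between $\sum_\nu\max_\mu\ip{\tilde o_\mu}{o_\nu}^4$ and $\sum_\nu\max_\mu\ip{\tilde o_\mu}{o_\nu}^2$. It equals $p$ for perfect recovery. It is $o(p)$ exactly when almost every true vector is nearly orthogonal to all the estimated ones. Let $O'$ be a draw from the posterior, and define its \emph{accuracy}
\[
 a_p(\beta)=p^{-1}E\|O'O^T\|_4^4 .
\]

\begin{theorem}\label{th:main}
There are absolute constants $\beta_c,a_0>0$, and constants $s_0,C>0$ depending only on the law of $\theta$, with the following property. For each fixed $s\in(0,s_0]$ there is a sequence $\beta_p^*$ with
\[
 \limsup_{p\to\infty}|\beta^*_p-\beta_c|\le Cs
\]
such that:

\emph{(a)} If $\beta\le\beta_p^*-\varepsilon$ for a fixed $\varepsilon>0$, then $F_p(\beta)\to0$, and every orthogonal estimate $\tilde O(Y)$ has $E\|\tilde OO^T\|_4^4=o(p)$.

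\emph{(b)} If $\beta\ge\beta_p^*$, then $a_p(\beta)\ge a_0$ and $F_p(\beta)\ge\frac14a_0(\beta-\beta_p^*)$.
\end{theorem}

The proof is in Appendix \ref{app:main}, and the value of $\beta_c$ is given in \eqref{eq:betac}. Part (a) contains no error term in $s$. At a fixed ratio $n/p$ the limiting divergence is exactly zero, all the way up to the point at which recovery begins. Thus there is no intermediate phase in which sparsity helps prediction while the basis remains hidden. Nor is there one in which the accuracy is small but positive.

Part (a) does not say that the data are uninformative about $O$. The mutual information is of order $p^2$ throughout. Below the threshold, however, this information does not single out any basis vector.

\section{Locating the transition}

\subsection{Denoising an orthogonal matrix}

The answer is expressed through a simpler experiment, in which one observes
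\begin{equation}\label{eq:side}
 W=\sqrt h\,O+G/\sqrt p,
\end{equation}
where $G$ has independent $N(0,1)$ entries. Let $\psi_p(h)$ be $p^{-2}$ times the divergence of the law of $W$ from that of $G/\sqrt p$.

Let $\mu_h$ be the free additive convolution of the standard semicircle law with the law that puts mass $\frac12$ at each of $\pm\sqrt h$. This is the limiting symmetrized singular value law of $W$ (Benaych-Georges, 2009). Then $\psi_p(h)$ converges to
\begin{equation}\label{eq:psi}
 \psi(h)=\frac h2-\frac14-\iint\log|x-y|\,d\mu_h(x)\,d\mu_h(y).
\end{equation}
Formulas of this kind are known from rotationally invariant denoising (Troiani et al., 2022). A short derivation is included in Appendix \ref{app:prelim}.

\subsection{A variational formula}

Define
\[
 \Phi(\beta)=\max_{0\le r\le1}\Big\{\psi(4\beta r^3)-\tfrac32\beta r^4\Big\}.
\]
The variable $r$ plays the role of the inner product between a true basis vector and its posterior draw.

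\begin{theorem}\label{th:formula}
For each fixed $s\le s_0$ and $\beta>0$,
\[
 \limsup_{p\to\infty}|F_p(\beta)-\Phi(\beta)|\le C\beta s .
\]
At each $\beta$ where $\Phi$ is differentiable, $\lim_{s\to0}\limsup_{p\to\infty}|a_p(\beta)-2\Phi'(\beta)|=0$.
\end{theorem}

The proof is in Appendix \ref{app:formula}. To find where $\Phi$ becomes positive, note that $\psi$ is convex with $0\le\psi'\le\frac12$. Hence the restriction $r\le1$ may be dropped. Substituting $h=4\beta r^3$ gives
\[
 \Phi(\beta)=\max_{h\ge0}\big\{\psi(h)-\tfrac38h^{4/3}(4\beta)^{-1/3}\big\}.
\]
So $\Phi(\beta)>0$ exactly when $\beta$ exceeds
\begin{equation}\label{eq:betac}
 \beta_c=\frac{27}{2048}\,\min_{h>0}\frac{h^4}{\psi(h)^3}.
\end{equation}
We show below that $0<\psi(h)\le\min(Ch^2,h/2)$ for $h>0$. The minimum in \eqref{eq:betac} is therefore positive and attained at some $h_c\in(0,\infty)$. Using $h_c$ in the formula for $\Phi$ gives, with an absolute constant $c>0$,
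\begin{equation}\label{eq:kink}
 \Phi(\beta)\ge c(\beta-\beta_c),\qquad \beta_c\le\beta\le2\beta_c .
\end{equation}

\subsection{Many principal components}

Consider now the multi-component model with its usual Gaussian scores. There are $N$ cases, $P$ variables and $m\le N$ components, and case $i$ is
\begin{equation}\label{eq:multi}
 \sum_{j=1}^m v_i^j\rho^j+z_i\in\R^P,\qquad v_i^j\sim N(0,1),\quad z_i\sim N_P(0,I).
\end{equation}
The entries of the $\rho^j$ are independent copies of $\sqrt{\ell/P}\,\theta$, so each component has strength about $\ell$. Let $\mathbb P_\theta$ be the law of the data, and let $\mathbb P_G$ be their law when $\theta$ is replaced by a standard Gaussian.

\begin{theorem}\label{th:multi}
Suppose that $P/N\to c_1>0$ and $m/N\to c_2\in(0,1]$. Suppose also that some $s$ with $9\ell/c_1<s\le s_0$ satisfies
\[
 \frac{c_1}{c_2}\cdot\frac{\kappa^2s^4}{24}<\beta_c-Cs,
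\]
where $C$ is the constant of Theorem \ref{th:main}. Then $\KL(\mathbb P_\theta\|\mathbb P_G)=o(N^2)$.
\end{theorem}

The proof is in Appendix \ref{app:multi}. The Bayes predictor under $\mathbb P_G$ is rotationally equivariant, so it makes no use of the sparse basis. By the chain rule, its excess log loss over the Bayes predictor under $\mathbb P_\theta$ is $o(1)$ per case and per variable.

The hypothesis holds at all ratios $c_1,c_2$ once $\ell$ is small. For large $c_1$ it allows $\ell$ of order $c_1^{3/4}$. This is far above the level $c_1^{1/2}$ at which PCA detects a single component (Paul, 2007). The benefit of a sparse basis can therefore vanish entirely when the components are numerous.

\subsection{Scope}

The results fall short of a complete solution in three ways. They require $s\le s_0$. Above the threshold the formula has error $O(s)$, and $\beta^*_p$ is located only to within $O(s)$. For Gaussian scores we establish the universal phase but not its exact boundary. In addition, the estimator in Theorem \ref{th:main}(b) is a posterior draw, and we make no claim that it can be computed efficiently.

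\appendix
\section{Appendix}

\subsection{Preliminaries}\label{app:prelim}

Constants $C$ depend only on the law of $\theta$. The symbols $o(\cdot)$ and $O(\cdot)$ in powers of $p$ refer to fixed $s$, and are uniform for $\beta$ and $h$ in bounded sets. For matrices, $\ip AB=\tr A^TB$, and $\|A\|_F$ is the corresponding norm. Scalar functions act on vectors coordinatewise, and $\circ$ is the coordinatewise product.

\medskip\noindent\textbf{The coefficient density.}
Let $f$ be the density of $x_{i\nu}$ with respect to $N(0,1)$, and let $\varphi=f'/f$. With $\tau=s/(1-s)$,
\begin{equation}\label{eq:f}
 f(x)=(1-s)^{-1/2}\exp\Big\{-\frac{\tau x^2}2+\Lambda\Big(\frac{\sqrt s\,x}{1-s}\Big)\Big\},
 \qquad \Lambda(w)=\log Ee^{w\theta-\tau\theta^2/2}.
\end{equation}
The function $\Lambda$ is even. Its derivatives are cumulants of a bounded variable, so each is bounded. Also $\Lambda''(0)=1-s(\kappa+2)/2+O(s^2)$ and $\Lambda''''(0)=\kappa+O(s)$. Put $H(x)=x^3-3x$ and $\varphi_0=\kappa s^2H/6$. Expanding $\Lambda''$ about zero gives
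\begin{equation}\label{eq:phi}
 |\varphi'|\le Cs,\qquad |\varphi'(x)-\varphi_0'(x)|\le Cs^3(1+x^4).
\end{equation}
As $\varphi$ is odd, $|\varphi(x)-\varphi_0(x)|\le Cs^3(1+|x|^5)$. For standard Gaussians $g,g'$ with correlation $\rho$ we have $EH(g)H(g')=6\rho^3$.

\medskip\noindent\textbf{Gaussian inequalities.}
We use the following standard facts (Bakry, Gentil and Ledoux, 2014). If $\mu$ has density $L$ with respect to $\gamma$, then $\KL(\mu\|\gamma)\le\frac12E_\mu|\nabla\log L|^2$. There is also a coupling of $y\sim\mu$ and $g\sim\gamma$ with $E|y-g|^2\le2\KL(\mu\|\gamma)$. Lipschitz functions of $g$ are sub-Gaussian, and a centered function $u$ satisfies $\|u\|_{L^k}\le C_k\|\nabla u\|_{L^k}$. The Ornstein--Uhlenbeck operator with correlation $3^{-1/2}$ is a contraction from $L^2(\gamma)$ to $L^4(\gamma)$.

If $\mu\propto e^{-V}$ with $\|\nabla^2V-I\|_{op}\le\eta\le\frac12$, then the optimal transport map $T$ from $\gamma$ to $\mu$ satisfies
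\begin{equation}\label{eq:caff}
 \|\nabla T-I\|_{op}\le2\eta .
\end{equation}
This is Caffarelli's (2000) theorem applied to $T$ and to its inverse. If $V$ is even, then $T$ is odd. In particular, by \eqref{eq:phi}, $X$ is a $2$-Lipschitz image of a Gaussian matrix.

Finally, for a bounded vector $\xi$, the derivative of $I(\xi;\sqrt h\,\xi+g)$ in $h$ is half the minimum mean squared error (Guo, Shamai and Verd\'u, 2005). We call this the I-MMSE identity.

\medskip\noindent\textbf{Haar measure.}
Give the orthogonal group the Riemannian metric induced by $\|\cdot\|_F$. Geodesics have the form $e^{tA}Q$ with $A$ antisymmetric. Each of the two components has diameter at most $\pi\sqrt p$ and Ricci curvature $(p-2)/4$. On each component, an $L$-Lipschitz function is sub-Gaussian about its mean with variance proxy $CL^2/p$ (Meckes, 2019, Chapter 5). In particular there is an absolute $c_0>0$ such that, for Haar $Q$ and $v\ge0$,
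\begin{equation}\label{eq:trace}
 P(\tr Q\ge vp)\le e^{-2c_0v^2p^2},\qquad Ee^{v\tr Q}\le e^{Cv^2}.
\end{equation}

\medskip\noindent\textbf{An interpolating family.}
We allow $n=\beta p/\delta$ to be real. The data then consist of $\lfloor n\rfloor$ signals and one further signal in which $s$ is replaced by $t=s(n-\lfloor n\rfloor)^{1/4}$. We also reveal the matrix $W$ of \eqref{eq:side}.

Let $F(\beta,h)$ be $p^{-2}$ times the divergence of all these data from pure noise. Thus $F(\beta,0)=F_p(\beta)$ and $F(0,h)=\psi_p(h)$. Let $\hat O$ be the posterior mean and $O'$ a posterior draw, and put
\[
 Q=O'O^T,\qquad q(\beta,h)=p^{-1}E\tr Q=p^{-1}E\|\hat O\|_F^2,\qquad a(\beta,h)=p^{-1}E\|Q\|_4^4 .
\]
With $\mathcal T=\sum_\nu o_\nu^{\otimes4}$, we have $pa=E\|E[\mathcal T\mid\text{data}]\|^2$.

Reducing $\beta$ or $h$ amounts to discarding data or adding noise. Hence $F$, $q$ and $a$ are nondecreasing in both variables. For fixed $p$ they are continuous, and $q$ is Lipschitz in $h$. Jensen's inequality on the diagonal of $Q$, and the I-MMSE identity, give
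\begin{equation}\label{eq:dh}
 a\ge q^4,\qquad \partial_hF=q/2 .
\end{equation}

We have $p^2F=E\log Z$, where $Z$ is the likelihood ratio. Replacing $G$ by $GO^T$, which has the same law,
\begin{equation}\label{eq:Z}
 Z=\int\prod_{i,\nu}f\big((Qx_i)_\nu\big)\,\exp\Big\{hp\tr Q+\sqrt{hp}\,\ip GQ-\frac{hp^2}2\Big\}\,dQ .
\end{equation}
(The fractional signal uses $t$ in place of $s$.) By \eqref{eq:f}, $\log Z$ is the sum of a weighted sum of the $|x_i|^2$ and an $O(p)$-Lipschitz function of $(X,G)$. Consequently $\Var\log Z=O(p^2)$.

\medskip\noindent\textbf{The function $\psi$.}
At $\beta=0$, $\log Z$ is a function of the symmetrized empirical singular value law of $W$. It is $\sqrt h\,p^2$-Lipschitz for the $1$-Wasserstein distance. Let $B$ be the ball of radius $\varepsilon$ about $\mu_h$, and let $P_0$ denote the law of pure noise. Since $E_0[Z1_B]=P(B)\to1$,
\[
 \psi_p(h)=-p^{-2}\log P_0(B)+O(\varepsilon)+o(1).
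\]
Under $P_0$ the symmetrized law obeys a large deviation principle at speed $p^2$ with rate $\frac12\int x^2d\mu-\iint\log|x-y|\,d\mu\,d\mu-\frac34$ (Hiai and Petz, 1998). The principle holds in the $1$-Wasserstein topology because second moments are exponentially tight. Letting $\varepsilon\to0$ and using $\int x^2d\mu_h=1+h$ gives \eqref{eq:psi}.

By \eqref{eq:dh}, $\psi_p$ is convex with slope in $[0,\frac12]$, so the convergence is locally uniform. The Gaussian capacity bound gives $\psi_p(h)\ge\frac12\{h-\log(1+h)\}$. Jensen's inequality and \eqref{eq:trace} give $\psi_p(h)\le p^{-2}\log Ee^{hp\tr Q}\le Ch^2$.

\subsection{The variational formula: Proof of Theorem \ref{th:formula}}\label{app:formula}

\emph{Outline.} Lemma \ref{lem:signal} shows that $\partial_\beta F$ is close to $a/2$. Lemma \ref{lem:overlap} shows that $a$ is close to $q^4$ for most $h$. Together with \eqref{eq:dh}, these give a first-order differential equation for $F$, which we integrate. That last step is the adaptive interpolation of Barbier and Macris (2019); see also Mourrat (2021). The two lemmas are what is needed to use it when the overlap is a $p\times p$ matrix.

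\begin{lemma}\label{lem:signal}
There is a constant $C_1$ such that $|\partial_\beta F-a/2|\le C_1s$ whenever $n$ is not an integer.
\end{lemma}

\begin{proof}
Let $y$ be the fractional signal, and write $f_t,\varphi_t$ for $f,\varphi$ with $t$ in place of $s$. Condition on all other data, and let $\pi$ be the resulting posterior. The density of $y$ with respect to $\gamma$ is $\bar L=\int L_O\,d\pi(O)$, where $L_O(y)=\prod_\nu f_t(\ip{o_\nu}y)$.

By the chain rule and de Bruijn's identity, the derivative of $p^2F$ in $t$ is $J/(2t)$, where
\[
 J=E|\nabla\log\bar L(y)|^2=E\big[\varphi_t(O'y)^TQ\,\varphi_t(Oy)\big].
\]
Here $O'$ is drawn from the posterior given all the data, including $y$. Since $d\beta=\kappa^2t^3\,dt/(6p)$,
\begin{equation}\label{eq:dbeta}
 \partial_\beta F=\frac{3J}{\kappa^2t^4p}.
\end{equation}

The triple $(O,O',y)$ has density $L_OL_{O'}/\bar L$ with respect to $\pi\otimes\pi\otimes\gamma$. Its divergence from that law is at most $2p\,\KL(f_t\gamma\|\gamma)$, which is at most $Cpt^4$ by the logarithmic Sobolev inequality. We may therefore couple $y$ with a standard Gaussian $g$, independent of $(O,O')$, so that $E|y-g|^2\le Cpt^4$.

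The coordinates of $Oy$ and of $Og$ have bounded moments. By Cauchy--Schwarz,
\[
 E|H(Oy)-H(Og)|^2\le C\sqrt p\,\big(E|y-g|^2\big)^{1/2}\le Cpt^2 .
\]
With \eqref{eq:phi}, this shows that $\varphi_t(Oy)$ differs from $\kappa t^2H(Og)/6$ by at most $Ct^3\sqrt p$ in $L^2$. The same holds for $O'$. As $Q$ is orthogonal,
\[
 J=\frac{\kappa^2t^4}{36}E\big[H(O'g)^TQH(Og)\big]+O(t^5p)=\frac{\kappa^2t^4}{6}E\|Q\|_4^4+O(t^5p),
\]
with constants depending only on the law of $\theta$. Insert this in \eqref{eq:dbeta}.
\end{proof}

For a square matrix $A$, let $N(A)=\max_\Pi\ip A\Pi$, the maximum being over signed permutation matrices. This is a norm, and it is invariant under transposition. Suppose $\|A\|_{op}\le2$. Then $(A_{\mu\nu}^2/4)$ is doubly substochastic, so Birkhoff's theorem gives $\sum|A_{\mu\nu}|^3\le4N(A)$, and hence $\|A\|_4^4\le8N(A)$. Treating the diagonal separately, we find
\begin{equation}\label{eq:N}
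 |\tr Q-pq|\le N(Q-qI),\qquad \big|\|Q\|_4^4-pq^4\big|\le12\,N(Q-qI).
\end{equation}

\begin{lemma}\label{lem:overlap}
For each fixed $h_1>0$, $\int_0^{h_1}E\,N(Q-qI)\,dh=o(p)$.
\end{lemma}

The proof uses weak side information to control the posterior, as in Montanari (2008) and El Alaoui and Montanari (2022). The key point here is that a signed permutation is specified by $L\le p\log(2p)$ nats, which is negligible on the scale $p^2$.

\begin{proof}
Fix $\varepsilon\in(0,1)$, and put $\omega=q(\beta,h+\varepsilon)-q(\beta,h)$ and $R=\hat O\hat O^T$. Then
\[
 Q-qI=(O'-\hat O)O^T+\hat O(O-\hat O)^T+(R-qI).
\]

\emph{First two terms.} Given the data, $O$ and $O'$ are exchangeable. So the expected norm of each term has the form $E\ip{O-\hat O}{\Pi B}$, where $B$ is $O'$ or $\hat O$ and $\Pi$ is the random maximizer. Let $\mathcal D$ consist of the data and $O'$, and let $\check O=E[O\mid\mathcal D,\Pi]$. Since $\|B\|_F^2\le p$, the expectation is at most $(pE\|\check O-\hat O\|_F^2)^{1/2}$.

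Let $W'$ be a further observation of the form \eqref{eq:side}, with strength $\varepsilon$ and independent noise. The I-MMSE identity gives
\[
 \tfrac12\varepsilon p^2(1-q-\omega)\le I(O;W'\mid\mathcal D)\le L+I(O;W'\mid\mathcal D,\Pi)\le L+\tfrac12\varepsilon p\,E\|O-\check O\|_F^2 .
\]
Since $E\|O-\hat O\|_F^2=p(1-q)$, it follows that $E\|\check O-\hat O\|_F^2\le p\omega+2L/(\varepsilon p)$. Each of the two terms is therefore at most $p\sqrt{\omega+o(1)}$.

\emph{Third term.} The model is invariant under $O\mapsto\Pi O$, $W\mapsto\Pi W$. Hence $ER=qI$, and likewise at $h+\varepsilon$. For each $\Pi$ put $K=(2I+\Pi+\Pi^T)/4$. Then $0\preceq K\preceq I$ and
\[
 \ip{R-qI}\Pi=2\ip{R-qI}K-\tr(R-qI).
\]
The last term has mean zero. Let $W_K=\sqrt\varepsilon K^{1/2}O+G'/\sqrt p$, and let $J_K$ be the mutual information between $O$ and $W_K$ given the realized data. We have $E[(O-\hat O)(O-\hat O)^T\mid\text{data}]=I-R$, and $W_K$ can be generated from $W'$. The I-MMSE identity thus gives
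\[
 J_K\le\tfrac12\varepsilon p\ip{I-R}K,\qquad EJ_K\ge\tfrac12\varepsilon p\,(1-q-\omega)\tr K .
\]
Therefore $\ip{R-qI}K\le p\omega+2(EJ_K-J_K)/(\varepsilon p)$, simultaneously for all $K$.

Now $J_K$ is the conditional mean, given the data, of the information density
\[
 i_K=\tfrac12\varepsilon p\tr K+\sqrt{\varepsilon p}\,\ip{G'}{K^{1/2}O}-\log Z_K+\log Z .
\]
Here $Z_K$ is the likelihood ratio with $W_K$ added to the data. Write it as in \eqref{eq:Z}. The terms in $|x_i|^2$ cancel, so $i_K$ is an $O(p)$-Lipschitz function of independent Gaussians. There are at most $e^L$ values of $K$. By Jensen's inequality and the sub-Gaussian maximal inequality,
\[
 E\max_K|J_K-EJ_K|\le E\max_K|i_K-Ei_K|=O(p\sqrt L)=o(p^2).
\]
Hence $EN(R-qI)\le2p\omega+o(p)$.

Since $q$ is monotone with values in $[0,1]$, we have $\int_0^{h_1}\omega\,dh\le\varepsilon$. The upper limit of $p^{-1}\int_0^{h_1}EN(Q-qI)\,dh$ is thus at most $2\sqrt{h_1\varepsilon}+2\varepsilon$. Let $\varepsilon\to0$.
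\end{proof}

\noindent\textbf{Lower bound.}
Fix $r\ge0$, and move along a line on which $h$ decreases at rate $4r^3$ as $\beta$ increases. By \eqref{eq:dh} and Lemma \ref{lem:signal}, the derivative of $F$ along the line is at least $\frac12q^4-2r^3q-C_1s$. This is at least $-\frac32r^4-C_1s$. So for all $\beta,b\ge0$,
\begin{equation}\label{eq:line}
 F(\beta+b,0)\ge F(\beta,4br^3)-\tfrac32br^4-C_1bs .
\end{equation}
Starting the line at sample size zero gives $\liminf F_p(\beta)\ge\Phi(\beta)-C_1\beta s$.

\medskip\noindent\textbf{Upper bound.}
For $h_0\in[0,\varepsilon]$, solve $h'(b)=4q(\beta-b,h(b))^3$ on $[0,\beta]$ with $h(0)=h_0$. Integrating along this path,
\[
 F(\beta,h_0)\le\psi_p\Big(h_0+4\int_0^\beta q^3\,db\Big)-\frac32\int_0^\beta q^4\,db+\frac12\int_0^\beta(a-q^4)\,db+C_1\beta s .
\]
Define $r\in[0,1]$ by $\beta r^3=\int q^3$. Then $\int q^4\ge\beta r^4$, so the first two terms total at most $\Phi(\beta)+\varepsilon/2+o(1)$.

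Since $q$ is nondecreasing in $h$, the map $h_0\mapsto h(b)$ does not decrease distances. Also $a-q^4\ge0$. The average of the third term over $h_0$ is therefore at most
\[
 \frac\beta{2\varepsilon}\,\sup_{b\le\beta}\int_0^{\varepsilon+4\beta}(a-q^4)(b,h)\,dh .
\]
This tends to zero by \eqref{eq:N} and Lemma \ref{lem:overlap}. Since $F(\beta,0)\le F(\beta,h_0)$, letting $\varepsilon\to0$ proves the first assertion of the theorem.

For the second, Lemma \ref{lem:signal} and the monotonicity of $a_p$ give
\[
 \frac{F_p(\beta)-F_p(\beta-\varepsilon)}\varepsilon-C_1s\le\frac{a_p(\beta)}2\le\frac{F_p(\beta+\varepsilon)-F_p(\beta)}\varepsilon+C_1s .
\]
Let $p\to\infty$, then $s\to0$, then $\varepsilon\to0$.\qed

\subsection{A second moment bound}\label{app:second}

Theorem \ref{th:formula} shows only that $F_p=O(s)$ below the threshold. To remove this error we study the inner product of the likelihood ratios of two bases,
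\[
 \cZ(Q)=E\prod_\nu f(g_\nu)f\big((Qg)_\nu\big),\qquad g\sim N_p(0,I).
\]
Write
\[
 \log\cZ(Q)=\delta\|Q\|_4^4+\Gamma(Q).
\]

\begin{proposition}\label{prop:second}
If $s\le s_0$ and $\beta\le2\beta_c$, then $Ee^{2n\Gamma(Q)}\le e^{o(p^2)}$ for Haar $Q$.
\end{proposition}

\emph{Outline.} We show that $\Gamma$ has Hessian $O(s^5)$ everywhere, and that its value and gradient are negligible at typical points. Since $ns^5$ is a small multiple of $p$, concentration of Haar measure then controls the atypical points.

\medskip\noindent\textbf{Step 1: derivatives.}
We claim that
\begin{equation}\label{eq:hess}
 |\nabla\log\cZ|\le Cs^4\sqrt p,\qquad \|\nabla^2\Gamma\|_{op}\le Cs^5 .
\end{equation}
Let $\mu$ be the law of $z\in\R^p$ with density proportional to $\prod_\nu f(z_\nu)f(z'_\nu)$ with respect to $\gamma$, where $z'=Qz$. By \eqref{eq:phi} and \eqref{eq:caff}, we may write $z=T(g)$ with $T$ odd and $\|\nabla T-I\|_{op}\le Cs$. Let $U$ be $I$ or $Q$, and let $w$ be a unit vector. In each fixed $L^k$,
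\begin{align}
 \ip wz&=\ip wg+O(s),\label{eq:b1}\\
 \varphi'\big((Uz)_\nu\big)&=\varphi_0'\big((Ug)_\nu\big)+O(s^3),\label{eq:b2}\\
 \ip w{\varphi(Uz)}&=\ip w{\varphi_0(Ug)}+O(s^3).\label{eq:b3}
\end{align}
The leading terms are $O(1)$, $O(s^2)$ and $O(s^2)$ respectively, and no constant depends on $p$.

Indeed, \eqref{eq:b1} holds because the difference is odd in $g$ and $Cs$-Lipschitz. Then \eqref{eq:b2} follows from \eqref{eq:phi} and \eqref{eq:b1}. In \eqref{eq:b3} the difference is odd, with gradient
\[
 (\nabla T)^TU^T\big[w\circ\varphi'(Uz)\big]-U^T\big[w\circ\varphi_0'(Ug)\big].
\]
By \eqref{eq:b2} and Minkowski's inequality, this gradient has $L^k$ norm $O(s^3)$. The $L^k$ Poincar\'e inequality gives \eqref{eq:b3}, and also the size of its leading term.

Now differentiate along the geodesic $e^{tA}Q$. The first derivative of $\log\cZ$ is $E_\mu S_0$, where $S_0=\varphi(z')^TAz'$. Integrate by parts in $z'$. As $A$ is antisymmetric, the divergence of $A^T\varphi(z')$ vanishes, and so does $\varphi(z')^TA\varphi(z')$. What remains is
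\[
 \frac d{dt}\log\cZ=E_\mu S_1,\qquad S_1=\varphi(z')^TAQ\varphi(z).
\]
By \eqref{eq:b3}, this is at most $Cs^4\sum_\nu|A_\nu|\le Cs^4\sqrt p\,\|A\|_F$ in absolute value, where $A_\nu$ is row $\nu$ of $A$. This proves the first part of \eqref{eq:hess}.

Differentiating again,
\[
 \frac{d^2}{dt^2}\log\cZ=E_\mu S_2+\operatorname{Cov}_\mu(S_0,S_1),
\]
where $S_2$ is the derivative of $S_1$ at fixed $z$:
\[
 S_2=\sum_\nu\Big[\varphi'(z'_\nu)(Az')_\nu+\big(A^T\varphi(z')\big)_\nu\Big]\big(AQ\varphi(z)\big)_\nu .
\]
The gradients of $S_0$ and $S_1$ in $z$ are
\begin{align*}
 \nabla S_0&=Q^T\big[\varphi'(z')\circ Az'+A^T\varphi(z')\big],\\
 \nabla S_1&=Q^T\big[\varphi'(z')\circ AQ\varphi(z)\big]+\varphi'(z)\circ Q^TA^T\varphi(z').
\end{align*}
By \eqref{eq:b1}--\eqref{eq:b3} and H\"older's inequality, their $L^2$ norms are at most $Cs^2\|A\|_F$ and $Cs^4\|A\|_F$. The Poincar\'e inequality for $\mu$ then bounds the covariance by $Cs^6\|A\|_F^2$.

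Let $S_1^0,S_2^0$ be $S_1,S_2$ with $(z,\varphi)$ replaced by $(g,\varphi_0)$. Applying \eqref{eq:b1}--\eqref{eq:b3} to each summand gives
\[
 |E_\mu S_2-ES_2^0|\le Cs^5\sum_\nu|A_\nu|^2=Cs^5\|A\|_F^2 .
\]
Finally,
\[
 ES_1^0=\frac{\kappa^2s^4}6\sum_{\mu,\nu}(AQ)_{\mu\nu}Q_{\mu\nu}^3=\frac d{dt}\,\delta\|Q\|_4^4,
\]
and so $ES_2^0$ is the second derivative of $\delta\|Q\|_4^4$. This proves \eqref{eq:hess}.

\medskip\noindent\textbf{Step 2: typical values.}
We claim that for Haar $Q$,
\begin{equation}\label{eq:typical}
 E\log\cZ=O(1),\qquad \Var\log\cZ\to0 .
\end{equation}
Since $f$ is even, $\cZ$ has the same law on both components of the group. Let $\zeta_k$ be the likelihood ratio of $k$ signals from \eqref{eq:model} against white noise. It depends only on their $k\times k$ Gram matrix, and
\[
 E\cZ^k=E_\gamma\zeta_k^2\ge1 .
\]

We first bound $E\cZ$. Expand $\zeta_1$ in the Laguerre polynomials $L_j(|y|^2/2)$ with parameter $p/2-1$. These have Hermite degree $2j$, and squared norm
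\[
 \binom{j+p/2-1}j\ge\max\{1,(p/2j)^j\}.
\]
Their expectations under the model are $s^jb_j$, where $b_j=EL_j(|\theta_1|^2/2)$. The Laguerre generating function gives
\[
 \sum_jb_jv^j=w(v)^p,\qquad w(v)=(1-v)^{-1/2}E\exp\Big\{-\frac{v\theta^2}{2(1-v)}\Big\}.
\]
Since $w(0)=1$ and $w'(0)=0$, we have $|w(v)|\le e^{C|v|^2}$ for complex $|v|\le\frac12$. Cauchy's estimate at radius $\frac12\min(1,\sqrt{j/p})$ yields $b_j^2\le C^j\max(1,p/j)^j$. Hence $E\cZ\le\sum_j(Cs^2)^j\le2$ for small $s$.

By \eqref{eq:hess}, $\log\cZ$ is sub-Gaussian about its mean with a bounded variance proxy. Together with $1\le E\cZ\le2$, this gives $E\log\cZ=O(1)$ and $E\cZ^2=O(1)$.

We may assume that these bounds also hold with $3s$ in place of $s$. The function $\zeta_k$ at $s$ is the image of $\zeta_k$ at $3s$ under the Ornstein--Uhlenbeck operator with correlation $3^{-1/2}$. So $E_\gamma\zeta_k^4=O(1)$ for $k=1,2$.

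The Gram matrix is a sum of $p$ independent identically distributed terms, and it has a density for $p\ge2$. By Prokhorov's theorem (see Bally and Caramellino, 2016), its central limit theorem holds in total variation. The limiting entries are independent. The diagonal entries have variance $2+\kappa s^2$ under the model and $2$ under white noise. The off-diagonal entry has variance one under both.

It follows that under $\gamma$, $\zeta_k$ converges in law to a product of $k$ independent copies of one variable. By the $L^4$ bound, $E\cZ\to A_s$ and $E\cZ^2\to A_s^2$ for some $A_s\in[1,\infty)$. Thus $\cZ\to A_s$ in probability. The sub-Gaussian bound on $\log\cZ$ now gives \eqref{eq:typical}.

\medskip\noindent\textbf{Step 3: typical gradients.}
We have $E\|Q\|_4^4\le3$ and $|\nabla\|Q\|_4^4|^2\le16\sum Q_{\mu\nu}^6$. The last sum is at most $p$ and has mean $O(1/p)$. By the Poincar\'e inequality, \eqref{eq:typical} therefore holds for $\Gamma$ as well, and $|\nabla\Gamma|^2\le Cp$. The integrated Bochner formula and \eqref{eq:hess} give
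\[
 E(\Delta\Gamma)^2=E\|\nabla^2\Gamma\|_F^2+\frac{p-2}4E|\nabla\Gamma|^2\le Cp^2 .
\]
Hence
\[
 E|\nabla\Gamma|^2=-E\big[(\Gamma-E\Gamma)\Delta\Gamma\big]\le Cp\sqrt{\Var\Gamma}=o(p).
\]

\medskip\noindent\textbf{Step 4: conclusion.}
In each component there is thus a closed set of probability at least $\frac12$ on which $\Gamma=O(1)$ and $|\nabla\Gamma|=o(\sqrt p)$. Let $d(Q)\le\pi\sqrt p$ be the geodesic distance to this set. Taylor's formula and \eqref{eq:hess} give
\[
 \Gamma(Q)\le o(p)+Cs^5d(Q)^2 .
\]
Concentration gives $Ee^{cp\,d(Q)^2}=O(1)$ for an absolute $c>0$. Finally $2nCs^5=48C\beta sp/\kappa^2$, which is at most $cp$ when $s_0$ is small. This proves Proposition \ref{prop:second}.\qed

\subsection{The sharp transition: Proof of Theorem \ref{th:main}}\label{app:main}

With $c_0$ as in \eqref{eq:trace}, put
\[
 q_0=\min\big\{1,\sqrt{c_0/(4\beta_c)}\big\},\qquad r=q_0/3,\qquad a_0=r^4 .
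\]
Reduce $s_0$ so that $4C_1s_0\le a_0$. The next lemma says that a small overlap must in fact be zero.

\begin{lemma}\label{lem:gap}
Let $n$ be an integer and $\beta\le2\beta_c$. If $q(\beta,h_1)\le q_0$ for a fixed $h_1>0$, then $F_p(\beta)\to0$ and $a_p(\beta)\to0$.
\end{lemma}

\begin{proof}
Fix $h_2\in(0,h_1]$. By Lemma \ref{lem:overlap} there is $h=h(p)\le h_2$ at which $EN(Q-qI)=o(p)$. At this point $q\le q_0$. Choose $\eta_p\to0$ so slowly that the event $\mathcal G=\{N(Q-qI)\le\eta_pp\}$ has probability tending to one.

Let $Z_{\mathcal G}$ be the integral \eqref{eq:Z} restricted to $\mathcal G$. The ratio $Z_{\mathcal G}/Z$ is the posterior probability of $\mathcal G$, so it exceeds $\frac12$ with probability tending to one. By Markov's inequality, $Z\le8EZ_{\mathcal G}$ with probability at least $\frac12$. Since $\Var\log Z=O(p^2)$,
\[
 p^2F(\beta,h)\le\log EZ_{\mathcal G}+O(p).
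\]
Averaging \eqref{eq:Z} over $X$ and $G$ gives
\[
 EZ_{\mathcal G}=\int_{\mathcal G}\cZ(Q)^ne^{hp\tr Q}\,dQ .
\]
By \eqref{eq:N}, on $\mathcal G$ the integrand is $\exp\{p^2(\beta q^4+hq+o(1))+n\Gamma(Q)\}$. By \eqref{eq:trace}, $\mathcal G$ has Haar measure at most $\exp\{-2c_0q^2p^2+o(p^2)\}$. Cauchy--Schwarz and Proposition \ref{prop:second} now yield
\[
 0\le F(\beta,h)\le\beta q^4+hq-c_0q^2+o(1)\le hq-\tfrac12c_0q^2+o(1).
\]
It follows that $F_p(\beta)\le h_2+o(1)$ and $q\le2h_2/c_0+o(1)$. By monotonicity and \eqref{eq:N},
\[
 a_p(\beta)\le a(\beta,h)=q^4+o(1)\le(2h_2/c_0)^4+o(1).
\]
Let $h_2\to0$.
\end{proof}

Define $\beta_p^*=\inf\{\beta:a_p(\beta)\ge a_0\}$.

\medskip\noindent\textbf{Part (b).}
For $\beta\ge\beta^*_p$, monotonicity and continuity give $a_p(\beta)\ge a_0$. Lemma \ref{lem:signal} then gives $\partial_\beta F_p\ge a_0/2-C_1s\ge a_0/4$.

\medskip\noindent\textbf{Part (a), for $\beta\le2\beta_c$.}
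If $\beta+\varepsilon\le\beta_p^*$, then Lemma \ref{lem:signal} gives
\[
 F(\beta+\varepsilon,0)-F(\beta,0)\le\varepsilon(a_0/2+C_1s).
\]
By \eqref{eq:dh} and monotonicity,
\[
 F(\beta,4\varepsilon r^3)-F(\beta,0)\ge\varepsilon r^3\,q(\beta,2\varepsilon r^3).
\]
Combining these with \eqref{eq:line},
\[
 r^3q(\beta,2\varepsilon r^3)\le\tfrac12r^4+\tfrac32r^4+2C_1s\le3r^4 .
\]
So $q(\beta,2\varepsilon r^3)\le q_0$, and Lemma \ref{lem:gap} shows that $F_p(\beta)\to0$ and $a_p(\beta)\to0$.

For an orthogonal estimate $\tilde O$, the tensor $\tilde{\mathcal T}=\sum_\mu\tilde o_\mu^{\otimes4}$ has squared norm $p$. Hence
\[
 E\|\tilde OO^T\|_4^4=E\ip{\tilde{\mathcal T}}{E[\mathcal T\mid Y]}\le p\sqrt{a_p(\beta)}=o(p).
\]

\medskip\noindent\textbf{Location of $\beta_p^*$.}
Fix $\beta<\min(2\beta_c,\limsup\beta_p^*)$. Rounding $n$ down to an integer changes $F_p$ by $O(1/p)$. So by the previous step, $F_p(\beta)\to0$ along a subsequence. Theorem \ref{th:formula} and \eqref{eq:kink} then give $\beta\le\beta_c+Cs$. Once $Cs_0<\beta_c$, this shows that $\limsup\beta^*_p\le\beta_c+Cs$. In particular, the restriction $\beta\le2\beta_c$ in part (a) holds automatically for large $p$.

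In the other direction, $\Phi(\beta_c)=0$. Part (b) and Theorem \ref{th:formula} give
\[
 \tfrac14a_0(\beta_c-\beta_p^*)_+\le F_p(\beta_c)\le C\beta_cs+o(1).
\]
This completes the proof.\qed

\subsection{Proof of Theorem \ref{th:multi}}\label{app:multi}

Write the $P\times N$ data matrix of \eqref{eq:multi} as $\sqrt{\ell/P}\,\Theta V^T+\Xi$. Here $V$ is the $N\times m$ matrix of scores and $\Xi$ is white noise. By rotational invariance we may take $V^T=OU^T$, with $O$ an $m\times m$ Haar matrix and $U$ an independent Gaussian matrix. Revealing $U$ can only increase the divergence.

Let $Y=(\sqrt s\,\Theta+\sqrt{1-s}\,\Xi')O$, with $\Xi'$ white noise. This is model \eqref{eq:model} with $P$ signals in dimension $m$. The matrix $\sqrt{\ell/(Ps)}\,YU^T$ equals $\sqrt{\ell/P}\,\Theta V^T$ plus Gaussian noise whose rows have covariance $\ell(1-s)UU^T/(Ps)$.

Suppose $\|U\|_{op}\le3\sqrt N$. For large $N$ this covariance is at most $I$, so the data can be generated from $Y$ by adding further noise. The same procedure generates the data with Gaussian loadings when $Y$ is white noise. The conditional divergence given $U$ is therefore at most $\KL(P_Y\|\gamma)$, which is $o(N^2)$ by Theorem \ref{th:main}(a).

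The complementary event has probability at most $e^{-N/2}$. On it, reveal $O$ as well. The rows are then independent, and they have the same covariance under both laws. Their entropy is at least that of the noise. So the conditional divergence is at most
\[
 \frac P2\log\det\Big(I+\frac\ell PUU^T\Big)\le\frac\ell2\|U\|_F^2,
\]
and this event contributes $o(1)$.\qed

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Auddy, A. and Yuan, M. (2025). Large-dimensional independent component analysis: statistical optimality and computational tractability. \emph{Ann. Statist.} 53.

Bakry, D., Gentil, I. and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.

Bally, V. and Caramellino, L. (2016). Asymptotic development for the CLT in total variation distance. \emph{Bernoulli} 22.

Barbier, J., Camilli, F., Ko, J. and Okajima, K. (2025). Phase diagram of extensive-rank symmetric matrix factorization beyond rotational invariance. \emph{Phys. Rev. X} 15.

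Barbier, J., Ko, J. and Rahman, A. (2024). A multiscale cavity method for sublinear-rank symmetric matrix factorization. arXiv:2403.07189.

Barbier, J. and Macris, N. (2019). The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. \emph{Probab. Theory Related Fields} 174.

Benaych-Georges, F. (2009). Rectangular random matrices, related convolution. \emph{Probab. Theory Related Fields} 144.

Caffarelli, L. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214.

Coifman, R. and Wickerhauser, M. (1992). Entropy-based algorithms for best basis selection. \emph{IEEE Trans. Inform. Theory} 38.

El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68.

Guo, D., Shamai, S. and Verd\'u, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51.

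Hiai, F. and Petz, D. (1998). Eigenvalue density of the Wishart matrix and large deviations. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 1.

Johnstone, I. M. and Lu, A. Y. (2009). Sparse principal components analysis. arXiv:0901.4392.

Kabashima, Y., Krzakala, F., M\'ezard, M., Sakata, A. and Zdeborov\'a, L. (2016). Phase transitions and sample complexity in Bayes-optimal matrix factorization. \emph{IEEE Trans. Inform. Theory} 62.

Lelarge, M. and Miolane, L. (2019). Fundamental limits of symmetric low-rank matrix estimation. \emph{Probab. Theory Related Fields} 173.

Maillard, A., Krzakala, F., M\'ezard, M. and Zdeborov\'a, L. (2022). Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. \emph{J. Stat. Mech.}

Meckes, E. (2019). \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.

Montanari, A. (2008). Estimating random variables from random sparse observations. \emph{European Trans. Telecommunications} 19.

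Mourrat, J.-C. (2021). Hamilton--Jacobi equations for mean-field disordered systems. \emph{Ann. H. Lebesgue} 4.

Paul, D. (2007). Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist. Sinica} 17.

Rohe, K. and Zeng, M. (2023). Vintage factor analysis with Varimax performs statistical inference. \emph{J. Roy. Statist. Soc. B} 85.

Sakata, A. and Kabashima, Y. (2013). Statistical mechanics of dictionary learning. \emph{Europhys. Lett.} 103.

Semerjian, G. (2024). Matrix denoising: Bayes-optimal estimators via low-degree polynomials. \emph{J. Stat. Phys.} 191.

Spielman, D., Wang, H. and Wright, J. (2012). Exact recovery of sparsely-used dictionaries. \emph{Conference on Learning Theory}.

Troiani, E., Erba, V., Krzakala, F., Maillard, A. and Zdeborov\'a, L. (2022). Optimal denoising of rotationally invariant rectangular matrices. \emph{Mathematical and Scientific Machine Learning}.

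Zhai, Y., Yang, Z., Liao, Z., Wright, J. and Ma, Y. (2020). Complete dictionary learning via $\ell^4$-norm maximization over the orthogonal group. \emph{J. Mach. Learn. Res.} 21.

}
\end{document}
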